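\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{condition}{Condition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathscr G}
\newcommand{\I}{\mathbb I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\X}{\mathsf X}
\newcommand{\Y}{\mathsf Y}
\newcommand{\Z}{\mathsf Z}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{On the Bernstein--von Mises theorem in Darcy's problem:\\ two experiments suffice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In Darcy's problem the conductivity in a divergence form equation is inferred from noisy point values of a solution. Nickl and Paternain showed that smooth linear functionals of the conductivity can have zero Fisher information, which rules out a Bernstein--von Mises theorem. It is shown here that a second solution removes the obstruction. In every dimension $d\ge2$, two explicit experiments give an infinite-dimensional Bernstein--von Mises theorem, with rate $\sqrt N$ and efficient covariance, throughout an arbitrarily large bounded set of regular conductivities. The standard experiment is almost surely repaired by one further experiment with random boundary values. For $d=2,3$ no single experiment suffices. The proofs replace ellipticity of the information operator by a Lie bracket condition. They also use a general theorem by which van der Vaart's range condition is sufficient, as well as necessary, for the Bernstein--von Mises phenomenon.
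\end{abstract}

\section{Introduction}

Many \textit{inverse problems} lead to a regression model $Y_i=\G(\theta)(X_i)+\varepsilon_i$, $i\le N$, in which $\theta$ is an unknown coefficient of a partial differential equation and $\G(\theta)$ is its solution. A widely used approach \cite{S10} places a Gaussian prior on $\theta$ and reports credible sets of the posterior distribution. The strongest justification of such sets is a \textit{Bernstein--von Mises} (BvM) theorem in the sense of \cite{CN13}. It says that the posterior law of the averages $\langle\psi,\theta\rangle$, for smooth $\psi$, is approximately normal on the scale $1/\sqrt N$, with the smallest covariance that information theory permits. Such theorems are known for Schr\"odinger equations and non-Abelian $X$-ray transforms \cite{N20,MNP21}. Their proofs solve the equation $\I^*\I h=\psi$ among regular functions, where $\I$ is the linearisation of $\G$, and they rely on ellipticity of $\I^*\I$.

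The standard test case of the subject is \textit{Darcy's problem}, where $\theta$ is the conductivity in $\nabla\cdot(\theta\nabla u)=f$. It can be solved consistently \cite{NVW20,GN20}. However, by a theorem of van der Vaart \cite{vdV91}, the Fisher information for $\langle\psi,\theta\rangle$ is positive only if $\psi$ belongs to the range $R(\I^*)$, and Nickl and Paternain \cite{NP} found that this fails in Darcy's problem for large classes of smooth $\psi$. Later work has studied what remains possible. Liu, Chang and Hu \cite{LCH} obtain minimax rates for such functionals, which for $d\le4$ are typically slower than $1/\sqrt N$. R{\o}mer \cite{R24} and Baek and Papagiannouli \cite{BP} prove coverage results for credible sets of functionals that need not be efficiently estimable. Konen \cite{K26} describes $R(\I^*)$ abstractly. We know of no efficient infinite-dimensional BvM theorem for Darcy's problem.

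\smallskip

This article asks what has to be measured for such a theorem to hold. The same medium can be probed with several sources and boundary values, and we call each such choice an \textit{experiment}. The answer is that \textit{two experiments suffice in every dimension}. Theorem \ref{two} gives two trigonometric experiments for which the BvM theorem holds, for all smooth compactly supported $\psi$ jointly, at every conductivity in a prescribed bounded set. No smallness of that set is needed. Theorem \ref{random} shows that a given experiment with positive source, such as the one in \cite{NVW20,GN20}, is almost surely completed by a second one with random boundary values. In the physical dimensions $d=2,3$ the number two is minimal. In fact, with one experiment and a positive source, each non-zero $\psi$ has zero information at a generic conductivity (Theorem \ref{one}).

Several solutions have long been used in hybrid imaging to make linearised problems elliptic \cite{KS,Bal,AC,A22}. Here ellipticity would require the gradients of the solutions to span $\R^d$, which two gradients cannot do if $d\ge3$. We use their Lie brackets instead, as in H\"ormander's condition \cite{H67}, and obtain a right inverse of $\I^*$ that is a differential operator. That underdetermined equations can have such inverses is an idea of Gromov \cite[Section 2.3.8]{Gr}. The construction does not solve $\I^*\I h=\psi$, so the theory of \cite{MNP21} does not apply. We therefore first prove, for a general class of models, that $\psi\in R(\I^*)$ \textit{alone} implies the BvM theorem (Theorem \ref{bvm}). The closest result we know is in \cite{BP}, where exact coverage is derived from the range condition together with further hypotheses on bias and remainder terms.

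\section{The range condition in non-linear regression models}

\subsection{Measurement setup and prior}

Let $\cO\subset\R^d$, $d\ge2$, be a bounded connected domain with smooth boundary. We normalise Lebesgue measure so that $\cO$ has mass one, and write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\cO)$. The Sobolev spaces of scalar or vector-valued functions on $\cO$ are denoted by $H^k$. Further, $H^k_0$ is the closure in $H^k$ of the space $C_0^\infty$ of smooth functions with compact support in $\cO$, and $H^{-k}$ is its dual.

Fix integers $s>d/2$ and $\beta\ge10s$, a closed subspace $\cB\subset H^\beta$ and $\theta_*\in H^\beta$. Let $\Theta$ be a bounded, relatively open subset of $\theta_*+\cB$, and let $\G:\Theta\to H^\beta(\cO,\R^m)$ be measurable. For some $\theta_0\in\Theta$ we observe $D_N=(Y_i,X_i)_{i=1}^N$, where
\begin{equation}\label{model}
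Y_i=\G(\theta_0)(X_i)+\varepsilon_i,\qquad \varepsilon_i\sim\mathcal N(0,I_m),\quad X_i\sim\text{Uniform}(\cO),
\end{equation}
and all $\varepsilon_i,X_i$ are independent.

\begin{condition}\label{cG}
The set $\G(\Theta)$ is bounded in $H^\beta$. There is a linear operator $\I$, bounded from $H^k(\cO)$ to $H^k(\cO,\R^m)$ for $k=0,s,\beta$, such that uniformly in $\theta\in\Theta$,
\begin{align}
\|\G(\theta)-\G(\theta_0)-\I(\theta-\theta_0)\|_{H^s}&\lesssim\|\theta-\theta_0\|_{H^s}^2,\label{quad}\\
\|\theta-\theta_0\|&\lesssim\|\G(\theta)-\G(\theta_0)\|_{H^s}.\label{stab}
\end{align}
\end{condition}

\begin{condition}\label{cP}
The prior $\Pi$ is the law of $\theta_*+W$ conditioned on $\Theta$. Here $W$ is a centred Gaussian random element of $\cB$ whose reproducing kernel Hilbert space $\cH$ contains $C_0^\infty$ and $\theta_0-\theta_*$.
\end{condition}

The prior does not depend on $N$. We write $\Pi(\cdot|D_N)$ for the posterior and $\bar\theta_N$ for its mean.

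\subsection{A necessary and sufficient condition}

Let $\I^*$ be the $L^2$-adjoint of $\I$. For $\psi\in R(\I^*)$ let $w_\psi$ be the solution of $\I^*w=\psi$ of least norm. It lies in the closure of $\I(C_0^\infty)$, so that
\begin{equation}\label{fisher}
\|w_\psi\|^2=\sup_{0\ne h\in C_0^\infty}\frac{\langle\psi,h\rangle^2}{\|\I h\|^2}.
\end{equation}
This is the inverse efficient Fisher information for $\langle\psi,\theta\rangle$. The supremum is infinite exactly when $\psi\notin R(\I^*)$, see \cite{vdV91} and \cite[Theorem 2]{NP}.

\begin{theorem}\label{bvm}
Assume Conditions \ref{cG} and \ref{cP}.

(a) Let $E\subset R(\I^*)$ be a separable Hilbert space, continuously embedded in $L^2$, such that $\psi\mapsto w_\psi$ is Hilbert--Schmidt from $E$ to $L^2$. There is a centred Gaussian variable $\mathbb G$ in the dual $E^*$ with covariance $\langle w_\psi,w_{\psi'}\rangle$, and as $N\to\infty$,
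\begin{equation}\label{limit}
\sqrt N(\theta-\bar\theta_N)\,|\,D_N\to^d\mathbb G,\qquad \sqrt N(\bar\theta_N-\theta_0)\to^d\mathbb G\qquad\text{in }E^*.
\end{equation}
The first limit holds in probability for the bounded Lipschitz metric. In particular, for every $\psi\in R(\I^*)$ the corresponding limits for $\langle\psi,\theta\rangle$ equal $\mathcal N(0,\|w_\psi\|^2)$.

(b) If $\psi\in L^2\setminus R(\I^*)$, then for every $L>0$,
$$\sup_{c\in\R}\Pi\big(\sqrt N|\langle\psi,\theta\rangle-c|\le L\,\big|\,D_N\big)\to0\quad\text{in probability.}$$
\end{theorem}

In case (a), with $E\neq\{0\}$, the norm of $\mathbb G$ has a continuous distribution function that is strictly increasing on $(0,\infty)$. Hence the $E^*$-ball around $\bar\theta_N$ of posterior mass $1-\alpha$ has radius of order $1/\sqrt N$, and its frequentist coverage tends to $1-\alpha$.

\subsection{Proof of Theorem \ref{bvm}}

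We compare the posterior with that of the linearised model, a familiar device (see e.g.\ \cite{Lu,BP}). The latter is then diagonalised as in \cite{KVZ}. The standard facts about Gaussian measures and metric entropy that we use can be found in \cite[Sections 2.4, 2.6 and 4.3]{GN16}.

Write $h=\theta-\theta_0$ and $F_\theta=\G(\theta)-\G(\theta_0)$. Applying (\ref{quad}) and (\ref{stab}) along lines through $\theta_0$ gives $\|k\|\lesssim\|\I k\|_{H^s}$ for all $k\in\cB$. The interpolation inequality $\|v\|_{H^s}\lesssim\|v\|^{0.9}\|v\|_{H^\beta}^{0.1}$ therefore yields, uniformly on $\Theta$,
\begin{equation}\label{interp}
\|F_\theta\|_{H^s}\lesssim\|F_\theta\|^{0.9},\qquad\|h\|_{H^s}\lesssim\min(\|F_\theta\|,\|\I h\|)^{0.81}.
\end{equation}
Set $\delta_N=N^{-4/9}$ and $A_N=\{\theta\in\Theta:\|h\|_{H^s}\le N^{-0.35}\}$. Since $\delta_N^{0.81}=N^{-0.36}$, for large $N$ the set $A_N$ contains every $\theta\in\Theta$ with $\min(\|F_\theta\|,\|\I h\|)\le\delta_N$.

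\smallskip
\textit{Step 1: contraction.} The log-likelihood ratio against $\theta_0$ is
$$\ell_N(\theta)=\sqrt N\xi_N(F_\theta)-\frac N2\|F_\theta\|^2-\frac{\sqrt N}2\zeta_N(|F_\theta|^2),$$
where $\xi_N(v)=N^{-1/2}\sum_i\varepsilon_i\cdot v(X_i)$ and $\zeta_N(\phi)=N^{-1/2}\sum_i(\phi(X_i)-\int\phi)$. Point evaluations are uniformly bounded on $H^s$. So $\xi_N$ and $\zeta_N$ have bounded second moments as elements of the dual of $H^s$, and we may work on the event where both dual norms are at most $\log N$. As $H^s$ is an algebra, (\ref{interp}) gives
$$\Big|\ell_N(\theta)+\frac N2\|F_\theta\|^2\Big|\lesssim\sqrt N\log N\,\|F_\theta\|^{0.9}.$$
We have $N^{-1/2}\delta_N^{-1.1}=N^{-1/90}$ and $N\delta_N^2=N^{1/9}$. Thus for large $N$,
$$\ell_N\le-N^{1/9}/4\ \text{ if }\|F_\theta\|\ge\delta_N,\qquad \ell_N\ge-N^{1/9}/7\ \text{ if }\|F_\theta\|\le\delta_N/2.$$

To bound the prior mass of the second set, choose $\eta>0$ such that $\theta_0+K_\epsilon\subset\Theta$ for all $\epsilon$, where $K_\epsilon=\{k\in\cB:\|k\|\le\epsilon,\|k\|_{H^\beta}\le\eta\}$. The ball of radius $\eta/2$ in $\cB$ has positive probability under $W$, and it is covered by $\exp(C\epsilon^{-d/\beta})$ translates of the symmetric convex set $K_\epsilon$. Anderson's inequality and the Cameron--Martin formula give $\Pi(\theta_0+K_\epsilon)\gtrsim\exp(-C\epsilon^{-d/\beta})$. On this set $\|F_\theta\|\lesssim\epsilon+\epsilon^{1.8}$ by (\ref{quad}). Take $\epsilon$ to be a small multiple of $\delta_N$. Since $d/\beta<1/5$, we have $\epsilon^{-d/\beta}\lesssim N^{4/45}=o(N^{1/9})$. Hence for large $N$,
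\begin{equation}\label{contr}
\Pi(A_N^c|D_N)\le\exp(-N^{1/9}/10).
\end{equation}

\smallskip
\textit{Step 2: the linearised posterior.} Let $Q_N(\theta)=\sqrt N\xi_N(\I h)-N\|\I h\|^2/2$. On the same event, (\ref{quad}) implies
\begin{equation}\label{lan}
\sup_{A_N}|\ell_N-Q_N|\lesssim N^{1/2-0.7}\log N+N^{1-1.05}\to0.
\end{equation}
Let $\Gamma_N$ be the probability measure with density proportional to $e^{Q_N}$ with respect to the unconditioned law of $\theta_*+W$.

The operator $\I:\cH\to L^2$ is injective, and it factors through the embedding $H^\beta\subset L^2$. So there are an orthonormal basis $(e_k)$ of $\cH$ and an orthonormal sequence $(v_k)$ in $L^2$ with
$$\I e_k=\sigma_kv_k,\qquad0<\sigma_k\lesssim k^{-\beta/d}\le k^{-5}.$$
Moreover $\sum_k\|e_k\|^2_{H^\beta}=\mathbb E\|W\|_{H^\beta}^2<\infty$, and $\theta_0-\theta_*=\sum_kb_ke_k$ with $b\in\ell^2$. The variables $\xi_{N,k}=\xi_N(v_k)$ are centred and uncorrelated, with variance one. Write $h=\sum_kt_ke_k$ and $q_k=N\sigma_k^2/(1+N\sigma_k^2)$. Completing the square in each coordinate shows that under $\Gamma_N$,
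\begin{equation}\label{coord}
t_k=\sqrt{1-q_k}\,\nu_k+\sqrt{q_k(1-q_k)}\,\xi_{N,k}-(1-q_k)b_k,
\end{equation}
with i.i.d.\ standard normal $\nu_k$ independent of the data. For any continuous Hilbert seminorm $|\cdot|$ on $H^\beta$, the Cauchy--Schwarz inequality applied to the last term gives
$$\mathbb E\int|h|^2\,d\Gamma_N\le(2+\|b\|_{\ell^2}^2)\sum_k(1-q_k)|e_k|^2.$$
For the $H^\beta$-norm the right side tends to zero by dominated convergence. For $|h|=\|\I h\|$ it is $O(\sum_k\min(N^{-1},k^{-10}))=O(N^{-0.9})=o(\delta_N^2)$. Consequently $\Gamma_N(A_N)\to1$ in probability. With (\ref{contr}) and (\ref{lan}) we obtain, in probability,
\begin{equation}\label{tv}
\sup_{A_N}\Big|\frac{d\Pi(\cdot|D_N)}{d\Gamma_N}-1\Big|\to0,\qquad\|\Pi(\cdot|D_N)-\Gamma_N\|_{TV}\to0.
\end{equation}

\smallskip
\textit{Step 3: the limit.} Since $\cH$ is dense in $L^2$, the $v_k$ form a basis of the closure of $R(\I)$. It follows that $\psi\in R(\I^*)$ if and only if $\sum_k\langle\psi,e_k\rangle^2/\sigma_k^2<\infty$, and that in this case $\langle w_\psi,v_k\rangle=\langle\psi,e_k\rangle/\sigma_k$. Under $\Gamma_N$ the variable $\sqrt N\langle\psi,\theta\rangle$ is normal with variance $\sum_kq_k\langle\psi,e_k\rangle^2/\sigma_k^2$. For $\psi\notin R(\I^*)$ this tends to infinity, and (b) follows from (\ref{tv}).

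For (a), regard $z_k=e_k/\sigma_k$ as an element of $E^*$. The Hilbert--Schmidt hypothesis says that $\sum_k\|z_k\|_{E^*}^2<\infty$. Put $\mathbb G=\sum_k\nu_kz_k$, which has the stated covariance, and $S_N=\sum_k\xi_{N,k}z_k$. By (\ref{coord}), under $\Gamma_N$,
$$\sqrt Nh=\sum_k\Big(\sqrt{q_k}\,\nu_k+q_k\xi_{N,k}-\sqrt{q_k(1-q_k)}\,b_k\Big)z_k.$$
The second moment of $\|\sqrt Nh-\mathbb G-S_N\|_{E^*}$ is thus at most $(2+\|b\|_{\ell^2}^2)\sum_k(1-q_k)\|z_k\|_{E^*}^2$, which tends to zero. By (\ref{tv}), the posterior law of $\sqrt Nh-S_N$ converges to that of $\mathbb G$.

The means of $\sqrt Nh$ under the posterior and under $\Gamma_N$ differ by $o_P(1)$ in $E^*$. On $A_N$ this follows from (\ref{tv}). On $A_N^c$ use the Cauchy--Schwarz inequality for $\Gamma_N$, and use (\ref{contr}) and the boundedness of $\Theta$ for the posterior. Hence $\sqrt N(\bar\theta_N-\theta_0)=S_N+o_P(1)$. Finally, $S_N$ is a normalised sum of i.i.d.\ centred variables with the covariance of $\mathbb G$, so the central limit theorem in Hilbert space completes the proof. \qed

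\section{Application to Darcy's problem}

\subsection{Basic setting}

Fix $\beta\ge20d+10$, $0<\theta_{\min}<1$ and an arbitrary $M>0$, and let
\begin{equation}\label{Theta}
\Theta=\big\{\theta\in H^\beta:\ \theta|_{\partial\cO}=1,\ \min_{\bar\cO}\theta>\theta_{\min},\ \|\theta-1\|_{H^\beta}<M\big\}.
\end{equation}
Thus $\theta_*=1$ and $\cB=H^\beta\cap H^1_0$, and we take $s=2d+1$. The smooth elements of $\Theta$ form a parameter space of the type used in \cite{NP}. A Whittle--Mat\'ern field conditioned to vanish on $\partial\cO$, with $\cH=H^\alpha\cap H_0^1$ and $\alpha>\beta+d/2$, satisfies Condition \ref{cP} for all $\theta_0\in\Theta\cap H^\alpha$ at once.

An \textit{experiment} is a known pair $(f,g)\in C^\infty(\bar\cO)\times C^\infty(\partial\cO)$. Given $m$ experiments, let $u^j_\theta$ solve
\begin{equation}\label{pde}
\cL_\theta u:=\nabla\cdot(\theta\nabla u)=f_j\ \text{ in }\cO,\qquad u=g_j\ \text{ on }\partial\cO,
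\end{equation}
and put $\G(\theta)=(u^1_\theta,\dots,u^m_\theta)$ in (\ref{model}). Let $V_\theta$ be the inverse of $\cL_\theta$ with zero boundary values. Uniformly on $\Theta$,
\begin{equation}\label{ell}
\|V_\theta F\|_{H^{k+1}}\lesssim\|F\|_{H^{k-1}}\quad(0\le k\le\beta),\qquad\|u^j_\theta\|_{H^{\beta+1}}\lesssim1.
\end{equation}
This follows by induction from the energy estimate and regularity for the Laplacian, since $\Delta v=(\cL_\theta v-\nabla\theta\cdot\nabla v)/\theta$. In particular $\theta$ and $u_\theta^j$ are bounded in $C^{19d}(\bar\cO)$, which is more than the classical calculations below require.

We identify a vector field $\Z$ with the operator $\Z\cdot\nabla$, and write $T_\Z h=\nabla\cdot(h\Z)$. As in \cite[Theorem 4 and Proposition 4]{NP}, the linearisation of $\G$ and its adjoint are
$$\I_\theta h=\big(-V_\theta T_{\nabla u_\theta^j}h\big)_{j\le m},\qquad\I_\theta^*w=\sum_j\nabla u^j_\theta\cdot\nabla V_\theta w_j.$$
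Therefore $\psi\in R(\I_\theta^*)$ if and only if
\begin{equation}\label{transport}
\psi=\sum_j\nabla u^j_\theta\cdot\nabla y_j\quad\text{for some }y_j\in H^2\cap H^1_0.
\end{equation}

We say that the \textit{full BvM theorem} holds at $\theta_0$ if the following is true. The space $H_0^{2d+1}$ is contained in $R(\I_{\theta_0}^*)$, and for every prior satisfying Condition \ref{cP} the limits (\ref{limit}) hold for each single $\psi\in H_0^{2d+1}$, and also in $E^*=H^{-r}$ for every integer $r>5d/2+1$.

\begin{lemma}\label{red}
Consider the following two properties of $\theta_0\in\Theta$.
\begin{itemize}
\item[(S)] $\|h\|\lesssim\sum_j\|T_{\nabla u^j_{\theta_0}}h\|_{H^{2d-1}}$ for all $h\in\cB$.
\item[(R)] For $\theta=\theta_0$ and all $\psi\in C_0^\infty$, equation (\ref{transport}) has a solution with $\|y_j\|_{H^2}\lesssim\|\psi\|_{H^{2d+1}}$.
\end{itemize}
Property (S) implies Condition \ref{cG}, and it holds whenever $f_1>0$ on $\bar\cO$. Together, (S) and (R) imply the full BvM theorem.
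\end{lemma}

\begin{proof}
The bounds on $\G$ and $\I=\I_{\theta_0}$ follow from (\ref{ell}). With $h=\theta-\theta_0$ and $F^j=u^j_\theta-u^j_{\theta_0}$, subtracting the equations gives
$$\cL_\theta F^j=-T_{\nabla u^j_{\theta_0}}h,\qquad F^j-(\I h)_j=-V_{\theta_0}\nabla\cdot(h\nabla F^j).$$
The first identity and (S) give (\ref{stab}). It also gives $\|F^j\|_{H^{s+1}}\lesssim\|h\|_{H^s}$, so the second identity gives (\ref{quad}), even with the $H^{s+1}$-norm on the left.

For $k=h/\theta_0\in H_0^1$, integration by parts shows $\int k\,T_{\nabla u^1_{\theta_0}}h=\frac12\int f_1k^2$. This proves (S) when $f_1>0$, cf.\ \cite{NVW20}.

If (R) holds, then $w_j=\cL_{\theta_0}y_j$ solves $\I^*w=\psi$, so $\|w_\psi\|\lesssim\|\psi\|_{H^{2d+1}}$. This bound extends to $H^{2d+1}_0$ by density. The embedding $H_0^r\subset H_0^{2d+1}$ is Hilbert--Schmidt for $r>5d/2+1$, and Theorem \ref{bvm} applies.
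\end{proof}

\subsection{The bracket condition and a model example}

Let $m=2$, $\X=\nabla u^1_{\theta_0}$ and $\Y=\nabla u^2_{\theta_0}$. Let $\mathcal Z$ be the finite family consisting of $\X$, $\Y$ and their iterated Lie brackets of length at most $2d$. We say that the \textit{bracket condition} holds at $x\in\bar\cO$ if
\begin{equation}\label{bracket}
\text{the vectors }\big(\Z(x),\dv\Z(x)\big),\ \Z\in\mathcal Z,\text{ span }\R^{d+1}.
\end{equation}
This is an open condition on the derivatives of orders $1,\dots,2d+1$ of the two solutions at $x$. It is unaffected by dilations of $\R^d$ and by multiplying the solutions by non-zero constants. We will often use the brackets
$$\Z_0=\Y,\qquad\Z_{k}=[\X,\Z_{k-1}],\quad1\le k\le2d-1.$$

\begin{proposition}\label{alg}
If (\ref{bracket}) holds on a compact set $K\subset\bar\cO$, then (R) holds for all $\psi\in C_0^\infty$ supported in $K$. If $K=\bar\cO$, then (S) holds as well, and hence so does the full BvM theorem.
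\end{proposition}

\begin{proof}
Let $\mathsf M(x)$ be the matrix whose columns are the vectors in (\ref{bracket}). Near $K$ define $(a_\Z)_{\Z\in\mathcal Z}=\mathsf M^\top(\mathsf M\mathsf M^\top)^{-1}(0,\dots,0,1)^\top$. Then $\sum a_\Z\Z=0$ and $\sum a_\Z\dv\Z=1$. Consequently, near $K$,
\begin{equation}\label{inv}
\psi=-\sum_{\Z\in\mathcal Z}\Z(a_\Z\psi),\qquad h=\sum_{\Z\in\mathcal Z}a_\Z T_\Z h
\end{equation}
for all differentiable $\psi$ and $h$.

Each $\Z\in\mathcal Z$ is a linear combination of words of length between $1$ and $2d$ in the operators $\X,\Y$. Collecting words by their first letter gives $\Z=\X P_\Z+\Y P'_\Z$, with differential operators $P_\Z,P'_\Z$ of order at most $2d-1$. So (\ref{transport}) is solved by
$$y_1=-\sum_\Z P_\Z(a_\Z\psi),\qquad y_2=-\sum_\Z P'_\Z(a_\Z\psi).$$
These functions are supported in the support of $\psi$, and they satisfy the bound in (R).

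Next, $T_{[\Z,\Z']}=[T_\Z,T_{\Z'}]$, because $\dv[\Z,\Z']=\Z\dv\Z'-\Z'\dv\Z$. Thus $T_\Z$ is a combination of words in $T_\X,T_\Y$. Collecting these by their last letter gives $\|T_\Z h\|\lesssim\|T_\X h\|_{H^{2d-1}}+\|T_\Y h\|_{H^{2d-1}}$. Now (S) follows from (\ref{inv}).
\end{proof}

\begin{example}[The counterexamples of \cite{NP}]\label{ex}
Both model examples in \cite{NP} take $f_1=2$ and $g_1=(|x|^2-1)/d$, on a domain away from the origin or on the unit disk. On any domain, add the experiment
$$f_2=0,\qquad g_2=x_1+x_1x_2+x_2x_3+\dots+x_{d-1}x_d.$$
For $\theta_0=1$ we get $\X=2x/d$ and $\Y=\mathbf e_1+Ax$, where $\mathbf e_1$ is the first unit vector and $A$ is the adjacency matrix of a path with $d$ vertices. Now $[\X,\Y]=-2\mathbf e_1/d$, and $[c,\Y]=Ac$ for constant fields $c$. So $\mathcal Z$ contains non-zero multiples of $\mathbf e_1,A\mathbf e_1,\dots,A^{d-1}\mathbf e_1$, which span $\R^d$ and have divergence zero. As $\dv\X=2$, condition (\ref{bracket}) holds on $\bar\cO$. It persists for $\theta_0$ near $1$. Hence for small $M$ the full BvM theorem holds throughout $\Theta$.
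\end{example}

\subsection{Two experiments for all conductivities}

For large $M$ we have little control of the solutions of (\ref{pde}) for a given experiment. Rapid oscillation restores this control, since on small scales every $\theta\in\Theta$ is almost constant. Define
$$U_1(z)=-\sum_{l=1}^d2^l\cos z_l,\qquad U_2(z)=\sum_{l=1}^d\sin z_l,\qquad z\in\R^d.$$

\begin{theorem}\label{two}
Let $d\ge2$ and let $\Theta$ be as in (\ref{Theta}). There is $\lambda_0=\lambda_0(\cO,\beta,\theta_{\min},M)$ such that for every fixed $\lambda\ge\lambda_0$, and for the two experiments
$$f_j(x)=-\lambda^2U_j(\lambda x),\qquad g_j(x)=U_j(\lambda x),\qquad j=1,2,$$
the full BvM theorem holds at every $\theta_0\in\Theta$.
\end{theorem}

\begin{proof}
We first check (\ref{bracket}) on all of $\R^d$ for the fields $\X=\nabla U_1=\sum_l2^l\sin z_l\,\partial_l$ and $\Y=\nabla U_2=\sum_l\cos z_l\,\partial_l$. In one variable, $[\sin z\,\partial,\cos z\,\partial]=-\partial$ and $[\sin z\,\partial,-\partial]=\cos z\,\partial$. Therefore
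$$\Z_{2k}=\sum_l4^{lk}\cos z_l\,\partial_l,\qquad\Z_{2k+1}=-\sum_l4^{lk}2^l\,\partial_l,\qquad0\le k\le d-1.$$
The Vandermonde matrix $(4^{lk})$ is invertible. So each $\partial_l$ and each $\cos z_l\,\partial_l$ is a linear combination of the $\Z_k$ with constant coefficients. The fields $\partial_l$ span $\R^d$ and have divergence zero, and it remains to find a field with non-zero divergence at a given $z$. If some $\sin z_l\ne0$, take $\cos z_l\,\partial_l$. Otherwise $\dv\X(z)=\sum_l\pm2^l\ne0$.

By periodicity and compactness there is then $\epsilon=\epsilon(d)>0$ with the following property. A pair of functions satisfies (\ref{bracket}) at a point $z$ whenever its derivatives of orders $1,\dots,2d+1$ at $z$ are within $\epsilon$ of those of $(U_1,U_2)$.

Now let $\theta\in\Theta$ and put $\rho_j=u_\theta^j-\theta^{-1}U_j(\lambda\,\cdot)$. Since $\Delta U_j=-U_j$ and $\theta=1$ on $\partial\cO$,
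$$\cL_\theta\rho_j=\nabla\cdot\big(U_j(\lambda\,\cdot)\nabla\log\theta\big)\ \text{ in }\cO,\qquad\rho_j=0\ \text{ on }\partial\cO.$$
The global Schauder estimates (\cite[Theorem 8.33]{GT} for $k=1$, and \cite[Chapter 6]{GT} for $k\ge2$) give
$$\|\rho_j\|_{C^{k,1/2}}\lesssim\|U_j(\lambda\,\cdot)\nabla\log\theta\|_{C^{k-1,1/2}}\lesssim\lambda^{k-1/2},\qquad1\le k\le2d+1,$$
uniformly in $\theta\in\Theta$ and $\lambda\ge1$. By the Leibniz rule, for $1\le|\alpha|\le2d+1$,
$$\theta(x)\lambda^{-|\alpha|}\partial^\alpha u_\theta^j(x)=(\partial^\alpha U_j)(\lambda x)+O(\lambda^{-1/2}),$$
uniformly in $x\in\bar\cO$ and $\theta\in\Theta$. The left side is the derivative at $z=\lambda x$ of the function $z\mapsto\theta(x)u^j_\theta(z/\lambda)$. For large $\lambda$ the error is below $\epsilon$. By the invariance properties of (\ref{bracket}), the pair $(u_\theta^1,u_\theta^2)$ then satisfies it on $\bar\cO$, and Proposition \ref{alg} applies.
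\end{proof}

\subsection{Adding a random experiment}

The first experiment may be imposed by the application. Our next result shows that almost any choice of boundary values then serves for the second. Let $\phi_k\in C^\infty(\partial\cO)$ have dense linear span and satisfy $\sum_k\|\phi_k\|_{C^n}<\infty$ for every $n$. Let $\nu_k$ be i.i.d.\ standard normal variables, drawn once before the data are collected.

\begin{theorem}\label{random}
Let $d\ge2$ and let $\theta_0\in\Theta$ be smooth on $\bar\cO$. Suppose that $f_1>0$ on $\bar\cO$ and that $\nabla u^1_{\theta_0}$ does not vanish on $\partial\cO$. Take $f_2=0$ and $g_2=\sum_k\nu_k\phi_k$. Then for almost every $g_2$ the full BvM theorem holds at $\theta_0$.
\end{theorem}

If $g_1$ is constant, as in \cite{NVW20,GN20}, the hypothesis on $\nabla u^1_{\theta_0}$ follows from Hopf's lemma. Nothing is assumed about interior critical points. The proof is in Section \ref{prandom}.

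\subsection{One experiment is not enough}

\begin{theorem}\label{one}
Let $d\in\{2,3\}$ and $m=1$.

(a) For every experiment $(f,g)$ and every $\theta\in\Theta$, some $\psi\in C_0^\infty$ lies outside $R(\I_\theta^*)$.

(b) Let $f>0$ on $\bar\cO$. Let $\Theta'$ be the set of smooth $\theta\in\Theta$ for which $\nabla u_\theta$ does not vanish on $\partial\cO$, with the $C^\infty$-topology. For every $0\ne\psi\in C_0^\infty$, the set $\{\theta\in\Theta':\psi\in R(\I^*_\theta)\}$ is meagre in $\Theta'$.
\end{theorem}

Part (a) extends the argument of \cite[Section 3.5]{NP} to arbitrary experiments. The same section raises the problem of finding test functions in $\bigcap_\theta R(\I_\theta^*)$. By part (b) and Baire's theorem, in both model examples there are none in $C_0^\infty$ except zero. Near the constant conductivity on a ball, and with unknown boundary values of $\theta$, such instability of the range condition was proved in \cite{LCH}. Part (b) is proved in Section \ref{pone}.

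\begin{proof}[Proof of (a)]
Suppose $\psi\in C_0^\infty$ satisfies (\ref{transport}). As $d\le3$, the solution $y$ is continuous on $\bar\cO$. If $\Phi_t$ is the flow of $\nabla u_\theta$, then along every trajectory in $\cO$,
\begin{equation}\label{ftc}
y(\Phi_tx)-y(x)=\int_0^t\psi(\Phi_\tau x)\,d\tau.
\end{equation}
Indeed, approximating $y$ in $H^2$ by smooth functions gives this for almost every $x$, and both sides are continuous. In particular $\psi$ vanishes at every critical point of $u_\theta$ in $\cO$. This proves (a) if there is such a point.

If there is none, take $\psi\ge0$ and $x$ with $\psi(x)>0$. Since $u_\theta$ is bounded and increases at speed $|\nabla u_\theta|^2$, the trajectory through $x$ accumulates at $\partial\cO$ in both time directions. There $y=0$. But by (\ref{ftc}), $y$ is non-decreasing and non-constant along this trajectory, a contradiction.
\end{proof}

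\subsection{Concluding remarks}

\begin{remark}[Ellipticity]
In the interior, $\I_\theta^*\I_\theta$ has principal symbol $\theta^{-2}|\xi|^{-4}\sum_j(\xi\cdot\nabla u^j_\theta)^2$. For $m=2$ and $d\ge3$ it has characteristic directions over every point. Theorem \ref{two} thus gives an efficient BvM theorem for all smooth compactly supported test functions in a model whose information operator is nowhere elliptic.
\end{remark}

\begin{remark}[Test functions up to the boundary]
Suppose in Theorem \ref{random} that $g_1$ is constant. Then $\X$ is transversal to $\partial\cO$. For $\psi\in C^\infty(\bar\cO)$, solve $\X y=\psi$ near the boundary with $y|_{\partial\cO}=0$, and cut off $y$. The remainder $\psi-\X y$ lies in $C_0^\infty$. So all of $C^\infty(\bar\cO)$ is in $R(\I_{\theta_0}^*)$, and Theorem \ref{bvm} applies, for instance, to the mean conductivity $\int_\cO\theta$.
\end{remark}

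\begin{remark}[Scope]
The smoothness $\beta\ge20d+10$ has not been optimised. Our priors are conditioned on the bounded set $\Theta$, and the limits are for fixed $\theta_0$. Minimality of two experiments is claimed only for $d=2,3$. For $d\ge5$ one experiment can already give positive information for every $\psi\in C_0^\infty$, see \cite{LCH}.
\end{remark}

\section{Appendix}

\subsection{Proof of Theorem \ref{random}}\label{prandom}

Write $\theta=\theta_0$, $u=u^1_\theta$ and $v=u^2_\theta$, so that $\X=\nabla u$ is fixed and $\Y=\nabla v$ depends linearly on $g_2$. By Lemma \ref{red} only (R) has to be proved. We start with a form of the Runge property. Runge approximation and dimension counting were combined, for other constraints, in \cite{AC}.

\begin{lemma}\label{jets}
Let $x\in\bar\cO$ and $n\ge1$. The Taylor polynomials of degree $n$ at $x$ of the solutions $v\in C^\infty(\bar\cO)$ of $\cL_\theta v=0$ are exactly the polynomials $P$ of degree at most $n$ with $\cL_\theta P=O(|\cdot-x|^{n-1})$.
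\end{lemma}

\begin{proof}
The condition on $P$ is clearly necessary. For the converse, extend $\theta$ to a smooth positive function on the closure of an open ball $B\supset\bar\cO$. Let $\mu$ be a distribution of order at most $n$, supported at $x$, that annihilates all smooth solutions on $\bar B$. By linear duality it suffices to show $\mu(P)=0$.

Solve $\cL_\theta\omega=\mu$ in $B$ with $\omega=0$ on $\partial B$. By Green's formula the normal derivative of $\omega$ vanishes on $\partial B$ as well. Unique continuation in the connected set $B\setminus\{x\}$ shows that $\omega$ is supported at $x$. Since $\cL_\theta$ is elliptic, $\omega$ is zero or has order at most $n-2$. Hence $\mu(P)=\omega(\cL_\theta P)=0$.
\end{proof}

\textit{Step 1: finitely many parameters.} The dimension of the space in Lemma \ref{jets} does not depend on $x$, because $\Delta$ maps homogeneous polynomials of degree $k+2$ onto those of degree $k$. By density and compactness there is therefore $L$ such that boundary values in the span of $\phi_1,\dots,\phi_L$ produce all these Taylor polynomials, for $n=2d$ and every $x\in\bar\cO$. We condition on $(\nu_k)_{k>L}$ and regard $v$ as an affine function of $\nu=(\nu_1,\dots,\nu_L)$. We will use three facts.
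\begin{itemize}
\item[(i)] Let $p$ be a harmonic homogeneous polynomial of degree $k\in\{1,\dots,2d\}$. Some variation of $\nu$ changes $v$ by $p(\cdot-x)+O(|\cdot-x|^{k+1})$. This follows from Lemma \ref{jets} with $n=k$, as $\cL_\theta p=\nabla\theta\cdot\nabla p$.
\item[(ii)] For $0\ne e\in\R^d$, the constant vector $(e\cdot\nabla)^{k-1}\nabla p$ takes every value in $\R^d$ as $p$ ranges over these polynomials. To see this, rotate $e$ onto the first axis and use the real and imaginary parts of $(x_1+ix_l)^k$, $l\ge2$.
\item[(iii)] Let $\mathcal M$ be a manifold, and let a smooth map $\Xi(x,\nu)$ on an open subset of $\mathcal M\times\R^L$ be a submersion in $\nu$. If $\Sigma$ is a submanifold of codimension greater than $\dim\mathcal M$, then for almost every $\nu$ no $x$ satisfies $\Xi(x,\nu)\in\Sigma$. Indeed $\Xi^{-1}(\Sigma)$ has dimension less than $L$.
\end{itemize}
Let $\mathcal C=\{\X=0\}$, which is a compact subset of $\cO$.

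\smallskip
\textit{Step 2: almost surely (\ref{bracket}) holds on $\bar\cO\setminus\mathcal C$.} In (\ref{bracket}) we may replace $\dv\Z$ by $\dv_\theta\Z=\theta^{-1}\nabla\cdot(\theta\Z)$, as this is an invertible linear change in $\R^{d+1}$. We have
$$\dv_\theta\X=q:=f_1/\theta>0,\qquad\dv_\theta\Y=0,\qquad\dv_\theta\Z_k=\X\dv_\theta\Z_{k-1}-\Z_{k-1}q.$$
By induction, $\Z_k(x)$ equals $(\X(x)\cdot\nabla)^k\nabla v(x)$ plus a linear expression in derivatives of $v$ of order at most $k$. Also $\dv_\theta\Z_k$ involves only derivatives of $v$ of order at most $k$. Let $\Xi(x,\nu)$ be the $d\times2d$ matrix with columns
$$\Z_k-q^{-1}(\dv_\theta\Z_k)\X,\qquad0\le k\le2d-1,$$
evaluated at $x$. If it has rank $d$, then (\ref{bracket}) holds at $x$, since $q(x)\ne0$.

Let $x\notin\mathcal C$. By (i) and (ii), variations of degree $k+1$ change column $k$ arbitrarily and leave the earlier columns unchanged. So $\Xi$ is a submersion in $\nu$. The $d\times2d$ matrices of rank less than $d$ form finitely many submanifolds of codimension at least $d+1$. Now apply (iii) on $\cO\setminus\mathcal C$ and on $\partial\cO$.

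\smallskip
\textit{Step 3: almost surely the flow $\Phi_t$ of $\Y$ moves every point of $\mathcal C$ out of $\mathcal C$.} On $\mathcal C$ we have $\Delta u=q>0$. So $\mathcal C$ is covered by the hypersurfaces $S_l=\{x\in\cO:\partial_lu=0,\ \partial_l^2u>0\}$, $l\le d$. Fix $l$ and put $\varphi=\partial_lu$. By (i) and (iii), almost surely $\Y$ has no zero on $S_l$.

On the open set of $(x,\nu)\in S_l\times\R^L$ with $\Y(x)\ne0$, consider the map
$$\Xi(x,\nu)=(\Y\varphi,\Y^2\varphi,\dots,\Y^d\varphi)(x)\in\R^d.$$
A variation of degree $k$ as in (i) leaves the first $k-1$ entries unchanged. It changes the $k$-th entry at the rate $(\Y(x)\cdot\nabla)^{k-1}\nabla p\cdot\nabla\varphi(x)$, which is arbitrary by (ii). So $\Xi$ is a submersion in $\nu$, and by (iii) it almost surely has no zero on $S_l$. For $x\in\mathcal C\cap S_l$, the function $t\mapsto\varphi(\Phi_tx)$ then has a zero of finite order at $t=0$. Hence $\Phi_tx\notin\mathcal C$ for all small $t>0$.

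\smallskip
\textit{Step 4: conclusion.} We transport test functions along this flow, in the spirit of the orbit theorem \cite{Su}. Cover $\mathcal C$ by finitely many balls $B_n$, with times $t_n>0$, such that $\Phi_\tau(\bar B_n)\subset\cO$ for $0\le\tau\le t_n$ and $\Phi_{t_n}(\bar B_n)$ misses $\mathcal C$. A fixed partition of unity splits $\psi\in C_0^\infty$ as $\psi_0+\sum_n\psi_n$, where $\psi_n\in C_0^\infty(B_n)$ and $\psi_0$ vanishes on a fixed neighbourhood of $\mathcal C$. Then
$$\psi=\Y\Big(\sum_n\int_0^{t_n}\psi_n\circ\Phi_{-\tau}\,d\tau\Big)+\Big(\psi_0+\sum_n\psi_n\circ\Phi_{-t_n}\Big).$$
Both brackets belong to $C_0^\infty$, with $H^{2d+1}$-norm bounded by a multiple of $\|\psi\|_{H^{2d+1}}$. The first term is already of the form (\ref{transport}). The second is supported in a fixed compact subset of $\bar\cO\setminus\mathcal C$, so Step 2 and Proposition \ref{alg} apply to it. This proves (R). \qed

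\subsection{Proof of Theorem \ref{one}(b)}\label{pone}

The set in question is the union over $n\in\mathbb N$ of the closed sets
$$\{\theta\in\Theta':|\langle\psi,h\rangle|\le n\|\I_\theta h\|\text{ for all }h\in C_0^\infty\}.$$
It therefore suffices to derive a contradiction from the assumption that (\ref{transport}) has a solution $y_\theta$ for every $\theta$ in a non-empty open set $\mathcal U\subset\Theta'$.

\smallskip
\textit{Step 1: critical points.} For $\theta\in\Theta'$ and $x\in\cO$, the map $h\mapsto\nabla(\I_\theta h)(x)$ sends $C_0^\infty$ onto $\R^d$. To prove this, let $a\in\R^d$ be orthogonal to its range and put $\omega=V_\theta(a\cdot\nabla\delta_x)$. Testing with $h$ supported away from $x$ gives $\nabla u_\theta\cdot\nabla\omega=0$ on $\bar\cO\setminus\{x\}$. Thus the product of the normal derivatives of $u_\theta$ and $\omega$ vanishes on $\partial\cO$. The first factor has positive integral because $f>0$. So $\omega$ has zero Cauchy data on an open part of $\partial\cO$, and by unique continuation it is supported at $x$. Then $\cL_\theta\omega$ is zero or has order at least two, which forces $a=0$.

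The critical set of $u_\theta$ is compact in $\cO$, so finitely many $h$ achieve this surjectivity at all of its points. By the parametric transversality theorem we may therefore choose $\theta\in\mathcal U$ such that $u=u_\theta$ has only non-degenerate critical points. By surjectivity and the implicit function theorem, each of them sweeps out a neighbourhood of itself as the conductivity varies in $\mathcal U$. By (\ref{ftc}), $\psi$ vanishes near all critical points of $u$.

\smallskip
\textit{Step 2: a constraint on the linearisation.} Since $\Delta u>0$ at critical points, their stable manifolds for the flow of $\nabla u$ are null sets. So are the unstable manifolds of critical points other than minima. By Sard's theorem, the trajectories that are somewhere tangent to $\partial\cO$ also fill a null set. Hence there is a trajectory $\gamma$ that meets $\{\psi\ne0\}$ and leaves $\cO$ transversally in forward time. In backward time it can be taken either to do the same or to converge to a minimum $x_*$.

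Along $\gamma$, regard $\kappa=\psi/|\nabla u|^2$ as a function of the value of $u$. It vanishes near the ends of $\gamma$ but not identically, so we can fix $x\in\gamma$ with $\kappa'(u(x))\ne0$. For $(\tilde u,x')$ near $(u,x)$ define
$$J(\tilde u,x')=\int_{-T_-}^{T_+}\psi(\Phi^{\tilde u}_tx')\,dt,$$
where $\Phi^{\tilde u}$ is the flow of $\nabla\tilde u$. The fixed times $T_\pm$ are chosen so that $\Phi^u_{\pm T_\pm}x$ lie in $\cO$, close to the ends of $\gamma$ and beyond its last contacts with the support of $\psi$.

Transversal exits and non-degenerate minima are stable under perturbation. So for $(\theta',x')$ near $(\theta,x)$, equation (\ref{ftc}) shows that $J(u_{\theta'},x')$ equals $0$ in the first case. In the second case it equals $-y_{\theta'}(x_*(\theta'))$, where $x_*(\theta')$ is the perturbed minimum. In both cases it is independent of $x'$. Fix $x'\ne x$ close to $x$ with $u(x')=u(x)$, so that $x'\notin\gamma$, and set
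$$\mu(v)=\frac d{d\epsilon}\Big|_{\epsilon=0}\big[J(u+\epsilon v,x)-J(u+\epsilon v,x')\big].$$
This linear functional is bounded by the $C^1$-norm of $v$ on a compact set $K\subset\cO$, and $\mu(\I_\theta h)=0$ for all $h\in C_0^\infty$.

The last identity extends to all $h\in C^\infty(\bar\cO)$. Indeed, choose $h_n\in C_0^\infty$ equal to $h$ on a fixed neighbourhood of $K$, with $h_n\to h$ in $L^2$. Then $\I_\theta(h-h_n)$ tends to zero in $L^2$ and is annihilated by $\cL_\theta$ on that neighbourhood. By interior regularity it tends to zero in $C^1(K)$.

\smallskip
\textit{Step 3: the contradiction.} As in \cite{LCH}, we prescribe the perturbation of $u$ rather than that of $\theta$. Let $v$ be smooth and supported in a small ball around $x$ that misses the trajectory of $x'$. Solve $\nabla\cdot(h\nabla u)=-\cL_\theta v$ by integrating along the trajectories close to $\gamma$, with $h=0$ upstream of the ball and outside this tube. These trajectories exit transversally, so $h\in C^\infty(\bar\cO)$. As $\I_\theta h=v$, we conclude that $\mu(v)=0$.

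Now take $v=\chi\,\varphi(u)$, where $\chi$ is a cut-off function equal to one near $x$, and $0\ne\varphi\ge0$ is smooth and supported in a very short interval around $u(x)$. Along $\gamma$ we have $\nabla(u+\epsilon v)=(1+\epsilon\varphi'(u))\nabla u$. The perturbed flow thus traverses the same curve at a different speed, while the trajectory of $x'$ is unchanged. Therefore
$$\mu(v)=-\int_\gamma\psi\,\varphi'(u)\,dt=-\int\kappa\,\varphi'=\int\kappa'\varphi\ne0.$$
This contradiction completes the proof. \qed

\begin{thebibliography}{99}\small

\bibitem{A22} G.~S. Alberti. Non-zero constraints in elliptic PDE with random boundary values and applications to hybrid inverse problems. \textit{Inverse Problems} 38 (2022), 124005.

\bibitem{AC} G.~S. Alberti and Y. Capdeboscq. Combining the Runge approximation and the Whitney embedding theorem in hybrid imaging. arXiv:1904.02081.

\bibitem{BP} Y. Baek and K. Papagiannouli. Frequentist coverage of Bayes posteriors in nonlinear inverse problems with Gaussian priors. arXiv:2407.13970.

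\bibitem{Bal} G. Bal. Hybrid inverse problems and redundant systems of partial differential equations. arXiv:1210.0265.

\bibitem{CN13} I. Castillo and R. Nickl. Nonparametric Bernstein--von Mises theorems in Gaussian white noise. \textit{Ann. Statist.} 41 (2013), 1999--2028.

\bibitem{GT} D. Gilbarg and N.~S. Trudinger. \textit{Elliptic Partial Differential Equations of Second Order}. Springer, 1998.

\bibitem{GN16} E. Gin\'e and R. Nickl. \textit{Mathematical Foundations of Infinite-Dimensional Statistical Models}. Cambridge University Press, 2016.

\bibitem{GN20} M. Giordano and R. Nickl. Consistency of Bayesian inference with Gaussian process priors in an elliptic inverse problem. \textit{Inverse Problems} 36 (2020), 085001.

\bibitem{Gr} M. Gromov. \textit{Partial Differential Relations}. Springer, 1986.

\bibitem{H67} L. H\"ormander. Hypoelliptic second order differential equations. \textit{Acta Math.} 119 (1967), 147--171.

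\bibitem{KVZ} B.~T. Knapik, A.~W. van der Vaart and J.~H. van Zanten. Bayesian inverse problems with Gaussian priors. \textit{Ann. Statist.} 39 (2011), 2626--2657.

\bibitem{K26} D. Konen. Inverting the Fisher information operator in non-linear models. arXiv:2601.13254.

\bibitem{KS} P. Kuchment and D. Steinhauer. Stabilizing inverse problems by internal data. \textit{Inverse Problems} 28 (2012), 084007.

\bibitem{LCH} Y. Liu, X. Chang and Q. Hu. Minimax estimation of linear functionals in the Darcy inverse problem. arXiv:2611.01290.

\bibitem{Lu} Y. Lu. On the Bernstein--von Mises theorem for high dimensional nonlinear Bayesian inverse problems. arXiv:1706.00289.

\bibitem{MNP21} F. Monard, R. Nickl and G.~P. Paternain. Statistical guarantees for Bayesian uncertainty quantification in nonlinear inverse problems with Gaussian process priors. \textit{Ann. Statist.} 49 (2021), 3255--3298.

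\bibitem{N20} R. Nickl. Bernstein--von Mises theorems for statistical inverse problems I: Schr\"odinger equation. \textit{J. Eur. Math. Soc.} 22 (2020), 2697--2750.

\bibitem{NP} R. Nickl and G.~P. Paternain. On some information-theoretic aspects of non-linear statistical inverse problems. \textit{Proc. Int. Cong. Math. 2022}, Vol.~7, 5516--5538. Numbering refers to the arXiv version of July 2021.

\bibitem{NVW20} R. Nickl, S. van de Geer and S. Wang. Convergence rates for penalized least squares estimators in PDE constrained regression problems. \textit{SIAM/ASA J. Uncertain. Quantif.} 8 (2020), 374--413.

\bibitem{R24} G. R{\o}mer. Valid credible ellipsoids for linear functionals by a renormalized Bernstein--von Mises theorem. arXiv:2409.10947.

\bibitem{S10} A.~M. Stuart. Inverse problems: a Bayesian perspective. \textit{Acta Numer.} 19 (2010), 451--559.

\bibitem{Su} H.~J. Sussmann. Orbits of families of vector fields and integrability of distributions. \textit{Trans. Amer. Math. Soc.} 180 (1973), 171--188.

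\bibitem{vdV91} A.~W. van der Vaart. On differentiable functionals. \textit{Ann. Statist.} 19 (1991), 178--204.

\end{thebibliography}

\end{document}
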